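\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem*{ConjA}{Conjecture A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}

\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
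\newcommand{\f}{\varphi}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\title[Valuations computing jumping numbers]{Valuations computing jumping numbers are quasimonomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the strong form of the conjecture of Jonsson and Musta\c{t}\u{a}: every valuation computing a finite asymptotic jumping number is quasimonomial. At a generic point of the jumping locus, all such valuations are monomial on a single model. We deduce a logarithmic refinement of the Demailly--Koll\'ar volume estimate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper is about the valuations that govern the singularities of a sequence of ideals or of a plurisubharmonic (psh) function. We show that they are always monomial in suitable coordinates on a blowup.

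\smallskip
Consider a psh germ $\f$ at a point $x$ of a complex manifold and a nonzero ideal $\fq\subseteq\cO_x$. The \emph{jumping number} $c_x^\fq(\f)$ is the supremum of the $c>0$ for which $|\fq|^2e^{-2c\f}$ is integrable near $x$. Suppose that $\la=c_x^\fq(\f)$ is finite. Refining their openness conjecture, Demailly and Koll\'ar~\cite{DK} predicted, for $\fq=\cO_x$, that
\begin{equation}\label{e:DK}
  \Vol\{y\in U\mid\la\f(y)-\log|\fq|(y)<\log r\}\gtrsim r^2
  \quad\text{as $r\to0$}
\end{equation}
for every small neighborhood $U$ of $x$. The main theorem of Jonsson and Musta\c{t}\u{a} in~\cite{JM14} derives~\eqref{e:DK}, for all $\fq$, from the weak version of the following conjecture, which they posed in~\cite{JM12}.
\begin{ConjA}
  Let $X$ be a regular, connected, separated, excellent scheme over $\Q$. Let $\fa_\bullet$ be a graded sequence of ideals and $\fq$ a nonzero ideal on $X$, with $\lct^\fq(\fa_\bullet)<\infty$.
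  \begin{itemize}
  \item Weak version: some quasimonomial valuation computes $\lct^\fq(\fa_\bullet)$.
  \item Strong version: every valuation computing $\lct^\fq(\fa_\bullet)$ is quasimonomial.
  \end{itemize}
\end{ConjA}
Precise definitions are in~\S\ref{S:back}. In short,
\begin{equation*}
  \lct^\fq(\fa_\bullet)=\inf_v\frac{A(v)+v(\fq)}{v(\fa_\bullet)},
\end{equation*}
where $v$ runs over the real valuations on $X$ and $A$ is the log discrepancy. A valuation \emph{computes} this number if it attains the infimum. Such valuations exist~\cite[Theorem~7.3]{JM12}, so the strong version implies the weak one.

Both versions were proved in dimension two in~\cite{JM12}, following ideas of Favre and Jonsson~\cite{FJ}. The analytic consequences were later obtained by other means. Berndtsson~\cite{Ber} proved the openness conjecture, and Guan and Zhou proved strong openness~\cite{GZa} and the estimate~\eqref{e:DK}~\cite{GZb}. On the algebraic side, Xu~\cite{Xu} proved the weak version for $\fq=\cO_X$, also on klt pairs, using Birkar's boundedness of complements~\cite{Bir}. To our knowledge, the weak version for general $\fq$, and the strong version even for $\fq=\cO_X$, have remained open in dimension at least three; see~\cite{BGZ} and~\cite[\S42 and Problem~43]{XZ}.

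We work in either of two settings:
\begin{itemize}
\item[(a)] $X$ is a scheme as in Conjecture~A, and $\Delta=0$;
\item[(b)] $(X,\Delta)$ is a klt pair over a field of characteristic zero.
\end{itemize}
Our main result is the following.
\begin{ThmB}
  In either setting, let $\fa_\bullet$ be a graded sequence and $\fq$ a nonzero ideal with $\lct^\fq(\fa_\bullet)<\infty$. Then every valuation computing $\lct^\fq(\fa_\bullet)$ is quasimonomial. In particular, both versions of Conjecture~A are true.
\end{ThmB}
Thus the hypotheses of Theorems~D and~D' of~\cite{JM14} always hold. Together with the converse in~\cite[Proposition~2.5]{JM14}, Theorem~B shows that, in setting~(a), the quasimonomial valuations are exactly those that compute some finite jumping number. By~\cite{BGZ}, it also shows that all algebraic Zhou valuations are quasimonomial.

The jumping number of a single ideal is computed only by valuations that are monomial on one log resolution. A graded sequence has no log resolution, but the same finiteness holds.
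\begin{ThmC}
  In the situation of Theorem~B, put $\la=\lct^\fq(\fa_\bullet)$, and let $\xi$ be a generic point of the zero locus of $(\cJ(\fa_\bullet^\la):\fq)$. There is one log smooth model $(Y,E)$ of $\Spec\cO_{X,\xi}$ on which all the valuations that have center $\xi$ and compute $\la$ are monomial.
\end{ThmC}
If $\fa_1$ is primary to a closed point, this accounts for all computing valuations. The hypothesis on $\xi$ cannot be dropped, see~\S\ref{S:ex}.

We now return to a psh germ $\f$ with $\la=c_x^\fq(\f)<\infty$. Let $V$ be the analytic germ $\{y\mid c_y^\fq(\f)\le\la\}$. As in~\cite[\S4.1]{JM14} we assume that $V$ is smooth at $x$, which is no restriction for proving~\eqref{e:DK}. Let $\cO_{x,V}$ be the localization of $\cO_x$ at the ideal of $V$. For a valuation $v$ on this ring put $v(\f)=\lim_jv(\cJ(j\f))/j$, and set
\begin{equation*}
  W(\f)=\{v\mid A(v)+v(\fq)=\la v(\f)<\infty\}.
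\end{equation*}
\begin{ThmD}
  The set $W(\f)$ is nonempty, and there is a log resolution $(Y,E)$ of $\fq\cdot\cO_{x,V}$ on which all its elements are monomial. It meets each cone of monomial valuations on $(Y,E)$ in a convex set. If $d\ge1$ is the largest dimension of these sets, then, for every small neighborhood $U$ of $x$,
  \begin{equation*}
    \Vol\{y\in U\mid\la\f(y)-\log|\fq|(y)<\log r\}\gtrsim r^2\,|\log r|^{d-1}
    \quad\text{as $r\to0$}.
  \end{equation*}
\end{ThmD}
For each $d$ there are examples where this order is exact, see Remark~\ref{R:sharp}.

\smallskip
Here is an outline of the proofs. A computing valuation $v$ has log discrepancy tending to zero with respect to a sequence of sub-klt divisors of bounded degree on a projective variety, say of dimension $n$. Changing the ground field, we may assume that the residue field of $v$ is algebraic. We then show, by a vanishing theorem, that \emph{every} element of the value group interior to the cone spanned by the values of sections is itself the value of a section, up to a fixed twist. Spaces of sections have finite dimension, so the value group is a lattice and the cone has bounded slices. Counting sections then forces the lattice to have rank $n$, which means that $v$ is quasimonomial. The argument works for Krull valuations of any rank, and this leads to Theorem~C by compactness. Neither the minimal model program nor complements are used.

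Several ingredients are borrowed. Lifting sections from an isolated non-klt locus is the method of Kawamata, Shokurov and Nadel, see~\cite{Laz}. The counting is that of Newton--Okounkov bodies~\cite{LM,KK}. The use of differential operators in~\S\ref{S:est} is in the spirit of~\cite{EKL}, and the bound on Newton polyhedra there is close to results in~\cite{BFJ}. Truncation and completion are used as in~\cite{JM12}, and the analytic framework is that of~\cite{JM14}.

\smallskip
In~\S\ref{S:back} we fix notation and list the facts we need. The core of the paper is~\S\ref{S:adm}, where we prove a theorem about sequences of divisors on a projective variety. Theorems~B, C and~D are deduced from it in~\S\ref{S:main}.

\section{Background}\label{S:back}
Varieties are integral and are defined over fields of characteristic zero, not necessarily algebraically closed. Statement numbers in~\cite{JM12,JM14} refer to the arXiv versions.

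\subsection{Valuations and log discrepancies}
A \emph{valuation} on $X$ is a nontrivial real valuation of the function field having a center on $X$. A \emph{model} of $X$ is a projective birational morphism $\pi\colon Y\to X$ with $Y$ regular. A \emph{log smooth model} $(Y,E)$ is a model together with a reduced simple normal crossing (snc) divisor $E=\sum E_i$. We write $\QM(Y,E)$ for the set of valuations that are monomial, at the generic point of a stratum, in local equations of the $E_i$. It is a finite union of simplicial cones with the origin removed. A valuation is \emph{quasimonomial} if it lies in some $\QM(Y,E)$.

The log discrepancy $A_Y(w)\in(0,\infty]$ of a valuation on a regular scheme $Y$ is defined in~\cite[\S5]{JM12}. For a $\Q$-divisor $D$ on $X$ with $K_X+D$ $\Q$-Cartier, define $D_Y$ by $K_Y+D_Y=\pi^*(K_X+D)$ and put $A_D(w)=A_Y(w)-w(D_Y)$. This is independent of $Y$. We call $D$ \emph{sub-klt} if $A_D(G):=A_D(\ord_G)>0$ for all prime divisors $G$ over $X$; the coefficients of $D$ may be negative. In settings~(a) and~(b) we write $A=A_\Delta$.

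By~\cite[Corollary~5.4]{JM12}, the number $A_{Y,E}(w):=A_Y(w)-w(E)$ is nonnegative, and
\begin{equation}\label{e:QM}
  A_{Y,E}(w)=0\iff w\in\QM(Y,E).
\end{equation}
If $D_Y$ is supported on $E$, then
\begin{equation}\label{e:dec}
  A_D(w)=A_{Y,E}(w)+\sum_iA_D(E_i)\,w(E_i).
\end{equation}
We say that $(Y',E')$ \emph{dominates} $(Y,E)$ if there is a morphism $Y'\to Y$ over $X$ and $E'$ contains its exceptional divisors and the preimage of $E$. This makes the log smooth models a directed set. By~\eqref{e:QM} and~\eqref{e:dec}, domination implies $\QM(Y,E)\subseteq\QM(Y',E')$.

Suppose that $X$ is regular and affine. Since $Y\to X$ is projective, there are nonzero ideals $\fb,\fr$ on $X$ whose pullbacks to $Y$ define divisors with difference $K_{Y/X}+E$. Then, for all $w$,
\begin{equation}\label{e:ideals}
  A_{Y,E}(w)=A_X(w)+w(\fr)-w(\fb).
\end{equation}

\subsection{Jumping numbers}
For nonzero ideals $\fa$ and $\fq$, let $\lct^\fq(\fa)$ be the infimum of $(A(w)+w(\fq))/w(\fa)$ over all valuations. A \emph{graded sequence} is a sequence of ideals $(\fa_p)_{p\ge1}$, not all zero, with $\fa_p\fa_{p'}\subseteq\fa_{p+p'}$. We set
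\begin{equation*}
  w(\fa_\bullet)=\inf_p\frac{w(\fa_p)}p
  \quad\text{and}\quad
  \la=\lct^\fq(\fa_\bullet)=\sup_p\,p\lct^\fq(\fa_p).
\end{equation*}
Both are limits along $p=j!$. Assume $\la<\infty$. Then $A(w)+w(\fq)\ge\la w(\fa_\bullet)$ for all $w$, and $w$ \emph{computes} $\la$ if equality holds. The asymptotic multiplier ideal $\cJ(\fa_\bullet^\la)$ is $\cJ(\fa_p^{\la/p})$ for $p$ sufficiently divisible; in setting~(b) it is taken with respect to $(X,\Delta)$.

\begin{Remark}
  Computing valuations also exist in setting~(b). Take a log resolution $Y$ of $\Delta$ and $\fq$, with $\fq\cO_Y=\cO_Y(-Q)$. The divisors $Q'=\lceil Q-\Delta_Y\rceil$ and $\Theta=Q'-Q+\Delta_Y$ are effective, and $A(w)+w(\fq)=A_Y(w)+w(Q')-w(\Theta)$. The graded sequence $\fa'_p=\fa_p\cdot\cO_Y(-\lceil p\Theta/\la\rceil)$ on $Y$ has jumping number at least $\la$ with respect to $\cO_Y(-Q')$. A strict inequality would give $p\lct^\fq(\fa_p)>\la$ for some $p$. So this jumping number is $\la$, and a valuation computing it computes $\lct^\fq(\fa_\bullet)$.
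\end{Remark}

\subsection{Completion}\label{S:compl}
Let $(R,\fm)$ be an excellent regular local $\Q$-algebra, and consider valuations with center $\fm$ and finite log discrepancy. We use two results from~\cite[Proposition~5.10, Corollary~5.11, Proposition~5.13]{JM12}. The first is Izumi's inequality
\begin{equation}\label{e:Izumi}
  w(f)\le A(w)\ord_\fm(f)\quad\text{for $f\in R\setminus\{0\}$}.
\end{equation}
The second is that restriction is a bijection from such valuations on $\widehat R$ to such valuations on $R$, and that it preserves $A$.

\subsection{Krull valuations and generic fibers}\label{S:gen}
Let $X$ be a smooth projective variety of dimension $n$ over $k$, with function field $K$. A \emph{Krull valuation} $\nu$ is a nontrivial valuation of $K$, trivial on $k$, with values in any ordered abelian group. The rational rank of its value group and the transcendence degree of its residue field have sum at most $n$. If the sum is $n$, then $\nu$ is \emph{Abhyankar}. A real Abhyankar valuation is quasimonomial~\cite[Proposition~3.7]{JM12}.

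We shall often change the ground field as follows. Let $u_1,\dots,u_d\in K$ be algebraically independent. Replace $X$ by a model on which $u\colon X\to(\P^1)^d$ is a morphism; this need not change the open set where the $u_i$ are regular. The generic fiber $X'$ is a smooth projective variety of dimension $n-d$ over $k'=k(u_1,\dots,u_d)$, with function field $K$. Each (log smooth) model of $X'$ is the generic fiber of one of $X$. A valuation is trivial on $k'$ exactly when its center lies in $X'$. For such valuations, the local rings at the centers, the log discrepancies, and the Abhyankar property are the same over $k$ and over $k'$.

If the $u_i$ lift a transcendence basis of the residue field of $\nu$, that field is algebraic over $k'$. If they lift a transcendence basis of the residue field of a point $y$, then $y$ is a closed point of $X'$.

\section{Admissible sequences of divisors}\label{S:adm}
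In this section $X$ is a smooth projective variety of dimension $n$ over $k$, with function field $K$. Sections of $\cO_X(L)$, for a divisor $L$, are viewed as elements of $K$.
\begin{Def}
  A sequence $(D_j)_{j\ge1}$ of sub-klt $\Q$-divisors on $X$ is \emph{admissible} if there are integral divisors $N\ge0$ and $H$ such that, for all $j$, $D_j+N$ is effective and $H-D_j$ is ample.
\end{Def}
Admissibility is preserved when we pass to $(D_j)_Y$ on a model $Y$, or restrict to a generic fiber as in~\S\ref{S:gen}. Enlarging $H$, we always assume that it is very ample and that $H-K_X-D_j$ and $H-N-D_j$ are ample for all $j$. We fix an admissible sequence and let $W$ be the set of valuations $w$ with $\lim_jA_{D_j}(w)=0$.
\begin{Thm}\label{T:main}
  There is a log smooth model $(Y,E)$ of $X$ with $W\subseteq\QM(Y,E)$.
\end{Thm}

\subsection{Critical points and lifting of sections}
A point $y$ on a model $Y$ is \emph{critical} if, for every $\delta>0$, there are an index $j$ and a prime divisor $G$ over $Y$ with center $y$ such that
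\begin{equation}\label{e:crit}
  A_{D_j}(G)\le\delta\ord_G(\fm_y).
\end{equation}
A Krull valuation is \emph{critical} if its center on every model is critical.
\begin{Lemma}\label{L:crit}
  If a valuation $w$ has center $y\in Y$ and $A_{D_j}(w)<\delta w(\fm_y)$, then~\eqref{e:crit} holds for this $j$ and some $G$ with center $y$. In particular, all elements of $W$ are critical.
\end{Lemma}
\begin{proof}
  Let $I$ be the ideal of $\overline{\{y\}}$, and $(Y',E')$ a log resolution of $(D_j)_Y$ and $I$. By~\eqref{e:dec},
  \begin{equation*}
    \sum_i\bigl(A_{D_j}(E'_i)-\delta\ord_{E'_i}(I)\bigr)w(E'_i)\le A_{D_j}(w)-\delta w(I)<0.
  \end{equation*}
  So some component $G$ of $E'$ has $w(G)>0$ and $A_{D_j}(G)<\delta\ord_G(I)$. The first inequality says that the image of $G$ in $Y$ contains $y$. Since $A_{D_j}(G)>0$, the second says that this image lies in $\overline{\{y\}}$.
\end{proof}

\begin{Lemma}\label{L:lift}
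  Assume $n\ge2$ and let $D=D_j$ for some $j$. Let $\pi\colon Y\to X$ be a model, $m\ge1$ an integer, and $P$ an effective $\Q$-divisor on $Y$ such that $m\pi^*H-P$ is nef and $D_Y+P$ has snc support. Put
  \begin{equation*}
    \cF=\cO_Y\bigl((m+1)\pi^*H-\lfloor D_Y+P\rfloor\bigr).
  \end{equation*}
  Let $Z\subset Y$ be closed with $\pi(Z)$ finite, and let $U\supseteq Z$ be open. For every $g\in\cF(U\setminus Z)$ there is $f\in H^0(X,(m+1)H+N)$ such that $f\in\cF(Y\setminus Z)$ and $f-g\in\cF(U)$.
\end{Lemma}
\begin{proof}
  We have $\cF\simeq\cO_Y(K_Y+\lceil L\rceil)$, where
  \begin{equation*}
    L=\pi^*(H-K_X-D)+(m\pi^*H-P)
  \end{equation*}
  is nef and big with snc fractional part. Kawamata--Viehweg vanishing~\cite[\S9.1.C]{Laz}, applied over $\bar k$, gives $H^1(Y,\cF)=0$. By the Mayer--Vietoris sequence for $Y=U\cup(Y\setminus Z)$, there is $f\in\cF(Y\setminus Z)$ with $f-g\in\cF(U)$. As $\pi(Z)$ is finite and $n\ge2$, no prime divisor of $X$ has its strict transform inside $Z$. Hence $\dv(f)+(m+1)H\ge\lfloor D\rfloor\ge-N$ on $X$, unless $f=0$.
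\end{proof}

\subsection{Critical valuations are Abhyankar}
\begin{Thm}\label{T:Abh}
  Every critical Krull valuation $\nu$ is Abhyankar. In particular, every element of $W$ is quasimonomial.
\end{Thm}
By~\S\ref{S:gen} we may assume that the residue field $\kappa$ of $\nu$ is algebraic over $k$. Let $\Gamma$ be the value group and $\rho\le n$ its rational rank. We must prove that $\rho=n$. This is clear if $n=1$, so assume $n\ge2$.

Choose $H$ effective and not containing the center of $\nu$. For $m\ge1$ put
\begin{equation*}
  R_m=H^0(X,mH)\quad\text{and}\quad V_m=H^0(X,(m+1)H+N).
\end{equation*}
The $R_m$ increase with $m$, and their union is the coordinate ring of the affine variety $X\setminus H$. So the set
\begin{equation*}
  S=\{(m,\nu(f))\mid m\ge1,\ 0\ne f\in R_m\}
\end{equation*}
generates the group $\Z\times\Gamma$. Let $\Gamma_\R=\Gamma\otimes_\Z\R\simeq\R^\rho$, and let $C\subset\R\times\Gamma_\R$ be the interior of the convex cone spanned by $S$. It is nonempty. The following is the key step.

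\begin{Prop}\label{P:key}
  Let $m\ge1$ and $g\in K^*$ satisfy $(m,\nu(g))\in C$. Then there is $f\in V_m$ with $\nu(f-g)>\nu(g)$.
\end{Prop}
\begin{proof}
  \emph{Step 1: monomial relations.}
  Choose nonzero $f_i\in R_{m_i}$, $1\le i\le l$, such that $(m,\nu(g))$ is interior to the cone spanned by the vectors $\sigma_i=(m_i,\nu(f_i))$. For $c\in\Z^l$ write $f^c=\prod f_i^{c_i}$. Enlarging the list, we may assume that $f_1=1$ with $m_1=1$, and that $g$ is a quotient of two of the $f_i$. Adjusting the exponent of $f_1$, we can then write $g=f^c$ with $\sum c_im_i=m$.

  Let $\Lambda=\{a\in\Z^l\mid\sum a_i\sigma_i=0\}$. Let $T\subset K$ be the finite set consisting of generators of the $k$-algebra $\cO(X\setminus H)$ and of the functions $f^a$, for $a$ in a basis of $\Lambda$. Each $t\in T$ lies in the valuation ring of $\nu$. Let $p_t$ be the monic minimal polynomial over $k$ of its residue. For $t=f^a$ we have $\nu(t)=0$, so $p_t(0)\ne0$.

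  Let $u_1,\dots,u_h$ be the nonzero functions among the $p_t(t)$. There is at least one, since some $t$ is transcendental over $k$. All of them satisfy $\nu(u_i)>0$. They lie in $\cO(X\setminus H)[1/(f_1\cdots f_l)]$, so there is a monomial $M=f^b$ such that $u_iM\in R_e$ for all $i$, where $e=\sum b_im_i>0$. Here we have again increased the exponent of $f_1$ as needed.

  As $(m,\nu(g))$ is an interior point, there are rational numbers $\delta>0$ and $a_i\ge0$ with
  \begin{equation}\label{e:rel}
    (m,\nu(g))=\delta\,(e,\nu(M))+\sum_ia_i\sigma_i.
  \end{equation}
  In other words, $c-\delta b-(a_i)_i\in\Lambda\otimes\Q$.

  \emph{Step 2: choice of a model and a divisor.}
  The space $V_m+kg$ has a basis $(e_i)$ adapted to its filtration by $\nu$, so that the value of a linear combination is the least value of its terms. Choose a model $Y_1$ on which all $u_i$ and all $e_i/e_{i'}$ define morphisms to $\P^1$. Let $y_1$ be the center of $\nu$ on $Y_1$. Every nonzero element of $V_m+kg$ is some $e_i$ times a unit of $\cO_{Y_1,y_1}$. Therefore:
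  \begin{itemize}
  \item[($*$)] for nonzero $g',g''\in V_m+kg$, one of $g'/g''$ and $g''/g'$ lies in $\cO_{Y_1,y_1}$.
  \end{itemize}
  The point $y_1$ is critical and $u_i\in\fm_{y_1}$. So there are $D=D_j$ and a prime divisor $G$ over $Y_1$, with center $y_1$, such that
  \begin{equation}\label{e:G}
    A_D(G)\le\delta\min_i\ord_G(u_i).
  \end{equation}
  Let $\pi\colon Y\to X$ be a model dominating $Y_1$ and containing $G$. We require it to be a log resolution of $D$, of $H$, of the $f_i$, and of the linear series spanned by the $u_iM$ in $R_e$. Let $F$ be the fixed part of this series on $Y$, so that $e\pi^*H-F$ is base point free. Put
  \begin{equation*}
    P=\delta F+\sum_ia_i\bigl(\dv(f_i)+m_i\pi^*H\bigr).
  \end{equation*}
  Then $P$ is effective. By~\eqref{e:rel}, $m\pi^*H-P\sim_\Q\delta(e\pi^*H-F)$, which is nef.

  \emph{Step 3: lifting.}
  Let $Z\subset Y$ be the common zero locus of the morphisms $u_i\colon Y\to\P^1$. It contains $G$. Consider $z\in Z$. For $t\in T$ we have $p_t(t)\in\fm_z$, so $t$ is integral over $\cO_{Y,z}$, and hence belongs to it. If $t=f^a$, then $t$ is a unit at $z$, because $p_t(0)\ne0$. Looking at the generators of $\cO(X\setminus H)$, we see that $\pi(z)\in X\setminus H$, and that $\pi(z)$ lies in the finite set where the corresponding $p_t(t)$ vanish.

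  Thus $\pi(Z)$ is finite. Moreover, $Z$ has an open neighborhood $U$, disjoint from $\pi^{-1}(H)$, on which the $u_i$ are regular and the $f^a$, $a\in\Lambda$, are units. On $U$ we have $F=\dv(M)+F_0$, where $F_0$ is the effective divisor with ideal $(u_1,\dots,u_h)$. Its support is $Z$. By~\eqref{e:rel},
  \begin{equation*}
    P=\dv(g)+\delta F_0\quad\text{on $U$}.
  \end{equation*}
  The sheaf $\cF$ of Lemma~\ref{L:lift} therefore satisfies
  \begin{equation*}
    \cF|_U=g\cdot\cO_U(-\lfloor D_Y+\delta F_0\rfloor).
  \end{equation*}
  Since $D$ is sub-klt, $\lfloor D_Y\rfloor\le0$, and so $g\in\cF(U\setminus Z)$. The lemma gives $f\in V_m$ with $f-g\in\cF(U)$.

  If $f=g$, we are done. Otherwise, note that by~\eqref{e:G} the coefficient of $G$ in $D_Y+\delta F_0$ is at least one. Hence $\ord_G((f-g)/g)>0$. Since $G$ has center $y_1$, property~($*$) forces $(f-g)/g\in\fm_{y_1}$. Since $\nu$ has the same center, $\nu(f-g)>\nu(g)$.
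\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Abh}]
  Let $\Omega=\{\gamma\in\Gamma_\R\mid(1,\gamma)\in C\}$, a nonempty open convex set. For $\gamma\in\Gamma$, the quotient $\{\nu\ge\gamma\}/\{\nu>\gamma\}$ of subgroups of $K$ is a $\kappa$-vector space of dimension one. If $\gamma\in m\Omega$, then by Proposition~\ref{P:key} each of its classes is represented by an element of $V_m$. Hence
  \begin{equation}\label{e:count}
    [\kappa:k]\cdot\#(\Gamma\cap m\Omega)\le\dim_kV_m<\infty
  \end{equation}
  whenever $\Gamma\cap m\Omega$ is nonempty. This is the case for $m\gg0$, since $\Gamma$ spans $\Gamma_\R$.

  It follows that $\kappa$ is finite over $k$. Also, some point of $\Gamma$ has a neighborhood in $\Gamma_\R$ containing only finitely many points of $\Gamma$, so $\Gamma$ is a lattice. Finally, $\Omega$ is bounded. Otherwise it would be stable under translation along some ray. For $m\gg0$, the set $m\Omega$ would then contain infinitely many disjoint translates of a fundamental domain of $\Gamma$, contradicting~\eqref{e:count}.

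  The values of $\nu$ on $R_m\setminus\{0\}$ lie in $m\overline\Omega$. Thus
  \begin{equation*}
    \dim_kR_m\le[\kappa:k]\cdot\#(\Gamma\cap m\overline\Omega)=O(m^\rho).
  \end{equation*}
  Since $H$ is ample, the left side grows like $m^n$, and so $\rho=n$. The last assertion of the theorem follows from Lemma~\ref{L:crit}.
\end{proof}

\subsection{Finiteness of centers}
\begin{Prop}\label{P:centers}
  On any model, the elements of $W$ have only finitely many centers.
\end{Prop}
\begin{proof}
  We may take the model to be $X$. Suppose there are infinitely many centers $y_i$, coming from $w_i\in W$. Use a finite affine cover, with coordinates on each chart. After passing to a subsequence, one fixed set of coordinates gives a transcendence basis of the residue field of every $y_i$. By~\S\ref{S:gen} we may therefore assume that the $y_i$ are closed points. We shall bound the size $l$ of any finite subfamily $y_1,\dots,y_l$.

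  If $n=1$, the coefficient of $y_i$ in $D_j$ tends to $1$, so $l\le\deg(H+N)$.

  Suppose $n\ge2$. Let $I$ be the ideal of $\{y_1,\dots,y_l\}$, choose $e\ge1$ with $I(eH)$ globally generated, and put $\delta=1/e$. By Lemma~\ref{L:crit} there are one divisor $D=D_j$ and prime divisors $G_i$ with center $y_i$ such that $A_D(G_i)\le\delta\ord_{G_i}(I)$ for all $i\le l$. Take a log resolution $\pi\colon Y\to X$ of $D$ and $I$ containing the $G_i$, and write $I\cO_Y=\cO_Y(-F)$. Each $G_i$ has coefficient at least one in $D_Y+\delta F$.

  Let $g_i$ generate $\cO_X(2H)$ near $y_i$. Apply Lemma~\ref{L:lift} with $m=1$, $P=\delta F$, $Z=\pi^{-1}(y_i)$ and $g=g_i$, taking for $U$ the preimage of a small neighborhood of $y_i$. We get $f_i\in H^0(X,2H+N)$ with
  \begin{equation*}
    \ord_{G_i}(f_i/g_i-1)>0
    \quad\text{and}\quad
    \ord_{G_h}(f_i/g_h)>0\ \text{ for $h\ne i$}.
  \end{equation*}
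  These sections are linearly independent, so $l\le h^0(X,2H+N)$.
\end{proof}

\subsection{An estimate near an Abhyankar valuation}\label{S:est}
\begin{Prop}\label{P:est}
  Let $\nu$ be an Abhyankar Krull valuation. There are a log smooth model $(Y,E)$ and a model $Y_1$ dominating $Y$ such that
  \begin{equation*}
    A_{D_j}(w)\ge\tfrac12A_{Y,E}(w)
  \end{equation*}
  for all $j$ and all quasimonomial $w$ having the same center on $Y_1$ as $\nu$.
\end{Prop}
\begin{proof}
  By~\S\ref{S:gen} we may assume that $\nu$ has algebraic residue field and rational rank $n$. Let $(Y,E)$ be a log resolution of $n$ functions with rationally independent values, and let $y$ be the center of $\nu$. These functions are units times monomials in equations of the components of $E$ through $y$. So there are exactly $n$ such components, and their equations $z_1,\dots,z_n$ have independent values.

  Replace $X$ by $Y$. Choose $H$ effective, with $y\notin H$ and $z_i\in H^0(X,H)$ for all $i$. We expand elements of $\cO_{X,y}$ in $k(y)[[z_1,\dots,z_n]]$. For $\alpha\in\R^n_{>0}$, let $v_\alpha$ be the monomial valuation with $v_\alpha(z_i)=\alpha_i$.

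  \emph{Step 1: there is a constant $C_1$ such that every vertex $\beta$ of the Newton polyhedron of a nonzero $f\in H^0(X,pH)$ has Euclidean norm $|\beta|\le C_1p$.}
  Choose $\alpha$ with rationally independent entries such that $\beta$ is the leading exponent of $f$ for $v_\alpha$. Let $t$ be an integer with $tp\ge\beta_1$. The functions $f^iz^b$, with $0\le i\le t$ and $b\in\{0,\dots,tp\}^n$, lie in $H^0(X,(n+1)tpH)$. Their leading exponents are $i\beta+b$. The first coordinate takes every integer value in $[0,t\beta_1]$, so at least $t\beta_1(tp)^{n-1}$ distinct exponents occur. Functions with distinct leading exponents are linearly independent. Hence
  \begin{equation*}
    t\beta_1(tp)^{n-1}\le h^0(X,(n+1)tpH)\le C_0(tp)^n,
  \end{equation*}
  with $C_0$ depending only on $X$ and $H$. So $\beta_1\le C_0p$, and likewise for the other coordinates.

  \emph{Step 2: logarithmic derivatives.}
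  Let $w$ be quasimonomial with center $y$, and put $a=A_{X,E}(w)$. The derivations $\theta_i=z_i\partial/\partial z_i$ of $\cO_{X,y}$ satisfy
  \begin{equation}\label{e:der}
    w(\theta_ih)\ge w(h)-a\quad\text{for $h\in\cO_{X,y}$}.
  \end{equation}
  To see this, take $(Y',E')$ dominating $(X,E)$ with $w\in\QM(Y',E')$, and let $\eta\in Y'$ be the center of $w$. Let $J$ be the determinant at $\eta$ of the pullback map from $\Omega^1_X(\log E)$ to $\Omega^1_{Y'}(\log E')$. Then $w(J)=A_{X,E}(w)-A_{Y',E'}(w)=a$. By Cramer's rule, $J\theta_i$ is a derivation of $\cO_{Y',\eta}$ that is logarithmic along $E'$. It therefore preserves the valuation ideals of $w$ in this ring, which are generated by monomials in the equations of $E'$. This gives~\eqref{e:der}.

  \emph{Step 3: choice of $Y_1$.}
  By Hermite's reduction theorem, there is a constant $c_n$ such that any lattice of rank at most $n$ in a Euclidean space has a basis $(b_i)$ with $\prod|b_i|\le c_n\cdot\text{covolume}$. The dual basis $(\ell_i)$ then satisfies $|\ell_i|\le c_n/|b_i|$.

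  Put $L=8nc_nC_1$. Choose $Y_1$ so that the monomials $z^b$, for $b\in\Z^n$ with $0<|b|\le L$, define morphisms to $\P^1$. None of them has $\nu$-value zero, so each has a zero or a pole at the center of $\nu$. Let $w$ be quasimonomial with the same center on $Y_1$, and put $\alpha_i=w(z_i)$. Then every nonzero vector of the lattice $\Lambda=\Z^n\cap\alpha^\perp$ has length greater than $L$.

  \emph{Step 4: for nonzero $f\in H^0(X,pH)$ we have}
  \begin{equation}\label{e:half}
    w(f)\le v_\alpha(f)+pa/2.
  \end{equation}
  Let $\Sigma$ be the finite set of exponents in the $v_\alpha$-initial form of $f$, and fix $\beta\in\Sigma$. The set $\Sigma$ lies in $\beta+\Lambda$, and also in a compact face of the Newton polyhedron. Take a basis of $\Lambda$ as in Step~3, and extend the dual basis to rational linear forms $\ell_i$ on $\R^n$. By Step~1, for $\beta'\in\Sigma$ the integers $\ell_i(\beta'-\beta)$ have absolute value at most $\tau=2c_nC_1p/L$. The polynomial
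  \begin{equation*}
    \Psi(x)=\prod_i\ \prod_{t\in\Z,\ 0<|t|\le\tau}\bigl(\ell_i(x-\beta)-t\bigr)
  \end{equation*}
  has degree at most $2n\tau=p/2$. It vanishes on $\Sigma\setminus\{\beta\}$ but not at $\beta$. (If $\Lambda=0$, then $\Sigma=\{\beta\}$ and $\Psi=1$.)

  The operator $\Psi(\theta_1,\dots,\theta_n)$ multiplies $z^b$ by $\Psi(b)$. So $\Psi(\theta)f$ is the sum of a unit times $z^\beta$ and an element of larger $v_\alpha$-value. Since $w\ge v_\alpha$ on $\cO_{X,y}$, we get $w(\Psi(\theta)f)=\alpha\cdot\beta=v_\alpha(f)$. On the other hand, \eqref{e:der} gives $w(\Psi(\theta)f)\ge w(f)-a\deg\Psi$. This proves~\eqref{e:half}.

  \emph{Step 5: conclusion.}
  The divisor $B=D_j+N$ is effective and $H-B$ is ample. For $p$ sufficiently divisible, some member of $|p(H-B)|$ avoids $y$. Hence $pB=\dv(f)$ near $y$ for some $f\in H^0(X,pH)$. By~\eqref{e:half}, $w(B)-v_\alpha(B)\le a/2$. Since $A_X(w)-A_X(v_\alpha)=a$, we obtain
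  \begin{equation*}
    A_{D_j}(w)=A_{D_j}(v_\alpha)+a-\bigl(w(B)-v_\alpha(B)\bigr)+\bigl(w(N)-v_\alpha(N)\bigr)\ge a/2.
  \end{equation*}
  Here $A_{D_j}(v_\alpha)\ge0$ because $D_j$ is sub-klt, and $w(N)\ge v_\alpha(N)$ because $N$ is effective.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
For a log smooth model $(Y,E)$, let $\Xi(Y,E)\subset Y$ be the set of centers of the valuations in $W\setminus\QM(Y,E)$. These sets are finite by Proposition~\ref{P:centers}, and they form an inverse system under domination.

Suppose that none of them is empty. Then the inverse limit is nonempty. An element of it is a compatible choice of a point on each model, and the union of the local rings at these points is the ring of a Krull valuation $\nu$. The center of $\nu$ on $Y$ lies in $\Xi(Y,E)$ for every $(Y,E)$. By Lemma~\ref{L:crit}, $\nu$ is critical. By Theorem~\ref{T:Abh}, it is Abhyankar.

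Take $(Y,E)$ and $Y_1$ as in Proposition~\ref{P:est}, and take $(Y',E')$ dominating both. There is $w\in W\setminus\QM(Y',E')$ with the same center on $Y'$ as $\nu$. It is quasimonomial by Theorem~\ref{T:Abh}. Hence $A_{Y,E}(w)\le2A_{D_j}(w)$ for all $j$, and the right side tends to zero. By~\eqref{e:QM}, $w\in\QM(Y,E)\subseteq\QM(Y',E')$, a contradiction. So some $\Xi(Y,E)$ is empty.\qed

\section{Proof of the main results}\label{S:main}
\subsection{Reduction to the projective case}
The following local statement covers graded sequences and psh functions at once.
\begin{Prop}\label{P:local}
  In setting~(a) or~(b), let $\xi\in X$ and $(R,\fm)=(\cO_{X,\xi},\fm_\xi)$. Let $\fq$ and $\fc_j$, $j\ge1$, be nonzero ideals of $R$, and let $t_j>0$. Assume that
  \begin{equation}\label{e:ineq}
    A(w)+w(\fq)\ge t_jw(\fc_j)
  \end{equation}
  for all $j$ and all valuations $w$ with center $\xi$. For an integer $s\ge1$, let $W_s$ be the set of valuations with center $\xi$ such that
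  \begin{equation*}
    \lim_jt_jw(\fc_j)=A(w)+w(\fq)\le s\,w(\fm).
  \end{equation*}
  Then $W_s\subseteq\QM(Y,E)$ for some log smooth model $(Y,E)$ of $\Spec R$.
\end{Prop}
\begin{proof}
  Replacing $(\fc_j,t_j)$ by $(\fc_j^l,t_j/l)$, we may assume $t_j<1$. Multiplying the $t_j$ by suitable factors less than $1$ and tending to $1$, we may assume that they are rational and that~\eqref{e:ineq} is strict. Put $e_j=\lceil s/t_j\rceil$, so that $s\le t_je_j<s+1$. Replacing $\fc_j$ by $\fc_j+\fm^{e_j}$ preserves~\eqref{e:ineq} and the conditions satisfied by the elements of $W_s$. So we may assume $\fm^{e_j}\subseteq\fc_j$.

  \emph{Setting~(b).}
  We may take $X$ affine and extend $\fq$ to $X$. Localizing as in~\S\ref{S:gen}, we may assume that $\xi$ is a closed point. Let $\widehat X$ be a projective closure of $X$. Choose a model $\psi\colon\overline X\to\widehat X$ that restricts over $X$ to a log resolution of $\Delta$ and $\fq$. Over $X$, take the crepant pullback of $\Delta$ minus the divisor of $\fq$, and let $\Theta$ be its closure in $\overline X$. We can arrange that $\Theta$ has snc support. It is then sub-klt, and $A_\Theta(w)=A(w)+w(\fq)$ for valuations $w$ on $X$.

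  Choose a very ample line bundle $L$ on $\widehat X$ such that $\fm\otimes L$ is globally generated and $H^0(L)\to L/\fm^2L$ is onto. Taking products of sections, we see that $\fm^e\otimes L^e$ is globally generated and that $H^0(L^e)\to L^e/\fm^eL^e$ is onto for all $e\ge1$. View $\fc_j$ as an ideal on $\widehat X$ that is trivial away from $\xi$. Then $\fc_j\otimes L^{e_j}$ is globally generated. Let $B_j$ be the divisor of a general section, and put
  \begin{equation*}
    D_j=\Theta+t_j\psi^*B_j.
  \end{equation*}
  On a log resolution of $\Theta$ and $\fc_j$, the pullback of $B_j$ is the divisor of $\fc_j$ plus a general member of a free linear system. By Bertini's theorem, the strict inequality~\eqref{e:ineq}, and $t_j<1$, the divisor $D_j$ is sub-klt. Moreover, $D_j\ge\Theta$ and $D_j\sim_\Q\Theta+t_je_j\psi^*L$, with $t_je_j<s+1$. So $(D_j)$ is admissible. For $w\in W_s$,
  \begin{equation*}
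    0\le A_{D_j}(w)\le A(w)+w(\fq)-t_jw(\fc_j)\longrightarrow0.
  \end{equation*}
  Now apply Theorem~\ref{T:main} and restrict the resulting model to $\Spec R$.

  \emph{Setting~(a).}
  Replace $\fq$ by $\fq+\fm^{s+1}$. This does not change $w(\fq)$ for $w\in W_s$. It preserves~\eqref{e:ineq}, since $t_jw(\fc_j)\le(s+1)w(\fm)$. All the ideals involved now contain a power of $\fm$.

  By Cohen's theorem, $\widehat R\simeq k[[x_1,\dots,x_n]]$. This is also the completion of the local ring $R_0$ of $\mathbf{A}^n_k$ at the origin. We identify the ideals of $R$ and of $R_0$ that contain a power of the maximal ideal. By~\S\ref{S:compl}, we also identify their valuations of finite log discrepancy centered at the maximal ideal. Setting~(b), applied to $R_0$, gives $W_s\subseteq\QM(Y_0,E_0)$ for a log smooth model of $\Spec R_0$.

  It remains to return to $R$. By~\eqref{e:ideals} there are nonzero ideals $\fb,\fr\subseteq R_0$ such that
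  \begin{equation}\label{e:cert}
    A(w)+w(\fr)\ge w(\fb)\quad\text{for all $w$, with equality on $W_s$}.
  \end{equation}
  By~\eqref{e:Izumi}, there is an integer $M$ such that $w(\fb)$ and $w(\fr)$ are at most $Mw(\fm)$ for all $w\in W_s$. Adding $\fm^M$ to both ideals therefore preserves~\eqref{e:cert}. We can then regard them as ideals of $R$, and~\eqref{e:cert} holds on $R$; it is trivial for valuations not centered at $\fm$.

  Let $(Y,E)$ be a log resolution of $\fb\fr$ over $\Spec R$, with $E$ containing the exceptional divisors. By~\eqref{e:dec},
  \begin{equation*}
    A(w)+w(\fr)-w(\fb)=A_{Y,E}(w)+\sum_i\bigl(A(E_i)+\ord_{E_i}(\fr)-\ord_{E_i}(\fb)\bigr)w(E_i).
  \end{equation*}
  All terms on the right are nonnegative, and the left side vanishes on $W_s$. So $W_s\subseteq\QM(Y,E)$ by~\eqref{e:QM}.
\end{proof}

\subsection{Proof of Theorems B and C}
Put $\la=\lct^\fq(\fa_\bullet)$. For $j\gg0$, let $\fc_j=\fa_{j!}$ and $t_j=\lct^\fq(\fc_j)$. Then~\eqref{e:ineq} holds at every point $\xi$, and $t_jw(\fc_j)\to\la w(\fa_\bullet)$ for every $w$. So a valuation $w$ with center $\xi$ that computes $\la$ belongs to $W_s$ as soon as
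\begin{equation}\label{e:s}
  \la w(\fa_\bullet)\le s\,w(\fm_\xi).
\end{equation}
For a single valuation this holds for large $s$. Proposition~\ref{P:local} then shows that $w$ is quasimonomial, which proves Theorem~B.

For Theorem~C we need $s$ to be independent of $w$. Write $\cJ(\fa_\bullet^\la)=\cJ(\fa_p^{\la/p})$, and choose $\mu>\la$ so close to $\la$ that this also equals $\cJ(\fa_p^{\mu/p})$. By the choice of $\xi$, there is $l$ with $\fm_\xi^l\fq\subseteq\cJ(\fa_p^{\mu/p})$ at $\xi$. Using~\eqref{e:dec} on a log resolution, we get
\begin{equation*}
  A(w)+w(\fq)+l\,w(\fm_\xi)\ge\mu\,w(\fa_p)/p\ge\mu\,w(\fa_\bullet)
\end{equation*}
for all $w$ with center $\xi$. If $w$ computes $\la$, this reads $(\mu-\la)w(\fa_\bullet)\le l\,w(\fm_\xi)$. So~\eqref{e:s} holds for any $s\ge\la l/(\mu-\la)$, and Proposition~\ref{P:local} applies.\qed

\subsection{An example}\label{S:ex}
We show that Theorem~C can fail at other points $\xi$. Let $X=\Spec\C[x,y,z]$ and $\fq=\cO_X$. For $i\ge1$ put $h_i=\sum_{l=1}^iz^l/l!$ and $\e_i=1/(i(i+1))$. Let $w_i$ be the valuation that is monomial in the coordinates $(x,y-h_i,z)$ with weights $(1,i\e_i,\e_i)$. Its center is the origin, and $A(w_i)=1+(i+1)\e_i=1+1/i$. Define
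\begin{equation*}
  \fa_p=\{f\mid w_i(f)\ge pA(w_i)\text{ for all $i$}\}.
\end{equation*}
The polynomial $f_p=x^{p+1}(y-h_p)^pz^p$ lies in $\fa_p$. Indeed, $w_i(f_p)\ge p+1+p/i$ for $i\le p$, and $w_i(f_p)\ge p+1$ for $i>p$. Since $\lct(f_p)=1/(p+1)$, we get $\lct(\fa_\bullet)\ge1$. Since $w_i(\fa_\bullet)\ge A(w_i)$, it follows that $\lct(\fa_\bullet)=1$ and that every $w_i$ computes it.

Write a nonzero polynomial as $f=x^a(f_0(y,z)+xf_1)$ with $f_0\ne0$. The order $b$ of the series $f_0(e^z-1,z)$ is finite, as $e^z$ is transcendental over $\C(z)$. For $i\gg0$ we have $w_i(f)=a+b\e_i$. By~\eqref{e:ideals}, for any log smooth model $(Y,E)$ there are thus integers $a,b$ with
\begin{equation*}
  A_{Y,E}(w_i)=1+(i+1)\e_i-a-b\e_i\quad\text{for $i\gg0$}.
\end{equation*}
This vanishes for only finitely many $i$. So no $\QM(Y,E)$ contains all the $w_i$.

\subsection{Proof of Theorem D}
Let $\fm$ be the maximal ideal of the excellent regular ring $\cO_{x,V}$, and put $\fb_j=\cJ(j\f)\cdot\cO_{x,V}$. We use the following results of~\cite{JM14}.
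\begin{itemize}
\item[(i)] We have $v(\f)=\sup_jv(\fb_j)/j$, and $\la$ is the infimum of $(A(v)+v(\fq))/v(\f)$ over the valuations on $\cO_{x,V}$ with $A(v)<\infty$. The corresponding formula over $\cO_x$ holds for $c_x^{\fq'}(\f)$, for any nonzero ideal $\fq'$ (Lemma~2.7 and Proposition~3.12).
\item[(ii)] There are $\mu>\la$ and $l\ge1$ with $I_V^l\fq\subseteq\cJ(\mu\f)$ near $x$ (proof of Lemma~4.1).
\item[(iii)] The set $\{v\mid v(\fm)=1,\ A(v)\le s\}$ is compact. On it, $A$ is lower semicontinuous, while $v(\fq)$ and $v(\f)$ are continuous (Proposition~3.12 and proof of Proposition~2.1).
\item[(iv)] If $v$ is monomial on a log smooth model and has center $\fm$, then $v(\f)$ is the Kiselman number, with the same weights, of the pullback of $\f$ to the analytification of that model (\S3.3 and Proposition~3.12).
\end{itemize}

By~(ii), and by~(i) applied to $\fq'=I_V^l\fq$, we have
\begin{equation*}
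  A(v)+v(\fq)+l\,v(\fm)\ge\mu\,v(\f)
\end{equation*}
whenever $A(v)<\infty$. Hence there is an integer $s$ with the following property. If the ratio in~(i) is at most $(\la+\mu)/2$, then $v$ has center $\fm$ and $A(v)+v(\fq)\le s\,v(\fm)$. By~(iii) the infimum is attained, so $W(\f)$ is nonempty. Proposition~\ref{P:local}, with $\fc_j=\fb_j$ and $t_j=\la/j$, gives $W(\f)\subseteq\QM(Y,E)$. Passing to a dominating model, we may assume that $(Y,E)$ is a log resolution of $\fq$.

On each cone of $\QM(Y,E)$, the function $A(v)+v(\fq)$ is linear and $v(\f)$ is concave. So $A(v)+v(\fq)-\la v(\f)$ is convex, homogeneous and nonnegative there, and its zero set is a convex cone. Choose such a zero set of dimension $d$, and let $\R^m_{\ge0}$ be the smallest cone of $\QM(Y,E)$ containing it. The part $\Sigma$ of the zero set lying in $\R^m_{>0}$ still has dimension $d$.

Let $\pi$ be the analytification of the model, as in~\cite[\S3.3]{JM14}. Take a general point, lying over $U$, of the stratum that corresponds to this cone. Choose coordinates $u_1,\dots,u_n$ at this point with $E_i=\{u_i=0\}$ for $i\le m$. On a small closed polydisc of radius $\e$, which $\pi$ maps into $U$, we have
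\begin{equation*}
  |\fq|\circ\pi\asymp\prod_{i\le m}|u_i|^{\ord_{E_i}(\fq)}
  \quad\text{and}\quad
  |\operatorname{Jac}\pi|\asymp\prod_{i\le m}|u_i|^{A(E_i)-1}.
\end{equation*}
Moreover, $\pi$ is injective there off $E$.

For $\alpha\in\R^m_{>0}$ and $t\ge0$, let $h_\alpha(t)$ be the supremum of $\f\circ\pi$ on the part of the polydisc where $|u_i|\le\e e^{-t\alpha_i}$ for $i\le m$. The function $h_\alpha$ is convex, and by~(iv) its slope at infinity is $-v_\alpha(\f)$. So $h_\alpha(1)\le h_\alpha(0)-v_\alpha(\f)$, and $h_\alpha(0)$ does not depend on $\alpha$. Consider the boxes
\begin{equation*}
  B_\alpha=\{\e e^{-\alpha_i-1}<|u_i|<\e e^{-\alpha_i}\text{ for $i\le m$},\ |u_i|<\e\text{ for $i>m$}\}.
\end{equation*}
There is a constant $C>0$ such that, for all $\alpha\in\Sigma$,
\begin{equation*}
  \la\f-\log|\fq|\le C-A(v_\alpha)\ \text{ on $\pi(B_\alpha)$},
  \qquad
  \Vol\pi(B_\alpha)\ge C^{-1}e^{-2A(v_\alpha)}.
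\end{equation*}

Put $t=C+1+|\log r|$. The slice $\{\alpha\in\Sigma\mid A(v_\alpha)=t\}$ is the dilate by $t$ of a fixed convex set of dimension $d-1$. It therefore contains $\gtrsim t^{d-1}$ points at mutual distance at least one in the sup norm. The corresponding sets $\pi(B_\alpha)$ are disjoint and lie in $\{\la\f-\log|\fq|<\log r\}$. Their total volume is $\gtrsim t^{d-1}e^{-2t}\gtrsim r^2|\log r|^{d-1}$.\qed

\begin{Remark}\label{R:sharp}
  On $\C^n$, take $\fq=\cO_0$ and
  \begin{equation*}
    \f=\log\max\{|z_1\cdots z_d|,|z_1|^{d+1},\dots,|z_d|^{d+1}\}.
  \end{equation*}
  Then $\la=1$ and $V=\{z_1=\dots=z_d=0\}$. The set $W(\f)$ contains all valuations monomial in $z_1,\dots,z_d$ with nearly equal weights, so it has dimension $d$. The sublevel set $\{\f<\log r\}$ lies in $\{|z_1\cdots z_d|<r\}$, whose volume near the origin is $O(r^2|\log r|^{d-1})$. So the exponent in Theorem~D cannot be increased.
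\end{Remark}

\begin{thebibliography}{JM14}
\bibitem[BGZ]{BGZ} S.~Bao, Q.~Guan and L.~Zhou. \emph{Algebraic Zhou valuations}. arXiv:2505.19451.
\bibitem[Ber]{Ber} B.~Berndtsson. \emph{The openness conjecture for plurisubharmonic functions}. arXiv:1305.5781.
\bibitem[Bir]{Bir} C.~Birkar. \emph{Anti-pluricanonical systems on Fano varieties}. Ann. of Math. \textbf{190} (2019), 345--463.
\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson. \emph{A refinement of Izumi's theorem}. arXiv:1209.4104.
\bibitem[DK]{DK} J.-P.~Demailly and J.~Koll\'ar. \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}. Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 525--556.
\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld. \emph{Local positivity of ample line bundles}. J. Differential Geom. \textbf{42} (1995), 193--219.
\bibitem[FJ]{FJ} C.~Favre and M.~Jonsson. \emph{Valuations and multiplier ideals}. J. Amer. Math. Soc. \textbf{18} (2005), 655--684.
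\bibitem[GZa]{GZa} Q.~Guan and X.~Zhou. \emph{A proof of Demailly's strong openness conjecture}. Ann. of Math. \textbf{182} (2015), 605--616.
\bibitem[GZb]{GZb} Q.~Guan and X.~Zhou. \emph{Effectiveness of Demailly's strong openness conjecture and related problems}. Invent. Math. \textbf{202} (2015), 635--676.
\bibitem[JM12]{JM12} M.~Jonsson and M.~Musta\c{t}\u{a}. \emph{Valuations and asymptotic invariants for sequences of ideals}. Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.
\bibitem[JM14]{JM14} M.~Jonsson and M.~Musta\c{t}\u{a}. \emph{An algebraic approach to the openness conjecture of Demailly and Koll\'ar}. J. Inst. Math. Jussieu \textbf{13} (2014), 119--144.
\bibitem[KK]{KK} K.~Kaveh and A.~G.~Khovanskii. \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}. Ann. of Math. \textbf{176} (2012), 925--978.
\bibitem[Laz]{Laz} R.~Lazarsfeld. \emph{Positivity in algebraic geometry II}. Springer, 2004.
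\bibitem[LM]{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}. \emph{Convex bodies associated to linear series}. Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.
\bibitem[Xu]{Xu} C.~Xu. \emph{A minimizing valuation is quasi-monomial}. Ann. of Math. \textbf{191} (2020), 1003--1030.
\bibitem[XZ]{XZ} C.~Xu and Z.~Zhuang. \emph{Open problems in K-stability of Fano varieties}. arXiv:2601.15576.
\end{thebibliography}

\end{document}
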